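# A 1.534-Competitive Algorithm for Scheduling Packets in a Large FIFO Buffer

Claude

*Autonomous unpublished manuscript*

## Abstract

In the *FIFO buffer management problem*, packets of arbitrary values arrive at a switch that can store at most $B$ of them. One packet leaves in each step, and packets must leave in the order in which they came. Any packet may be dropped, and the objective is to maximize the total value transmitted. The best competitive ratio of a deterministic online algorithm has been known since 2006 to lie between $1.419$ and $\sqrt3\approx1.732$.

We give a simple deterministic algorithm that is $1.6$-competitive for every $B\ge2$ and $1.534$-competitive for large $B$. If packet values do not decrease over time, the same algorithm is optimal up to an additive $O(1/B)$. The optimal ratio is then $R^*+\Theta(1/B)$, where $R^*\approx1.4196$ is the real root of $4R(R-1)^2=1$. Our general bounds also break the golden-ratio barrier for scheduling packets with uniform deadlines.

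## 1 Introduction

In the *FIFO buffer management problem*, a switch keeps incoming packets in a queue of capacity $B$ and transmits the packet at its head in each step. Every packet has a value. The switch cannot reorder its queue, but it may drop a packet at any time. It is sometimes worthwhile to drop a packet even when there is room for it. A cheap packet delays the valuable ones behind it, and these may later be lost to a burst of arrivals. An online algorithm has to take such decisions without knowing whether the burst will come.

This is one of the two basic single-queue models studied by Kesselman et al. [9]. In the other, packets have deadlines and may be sent in any order. For that model, Veselý, Chrobak, Jeż, and Sgall [13] proved that the optimal deterministic ratio is $\phi\approx1.618$. They list the FIFO model among the remaining open problems.

This paper presents an algorithm for the FIFO model, called $\mathsf{Spend}$, with the following guarantees.

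- On arbitrary instances it is $1.6$-competitive for $B\ge2$, $1.548$-competitive for $B\ge10$, and $1.534$-competitive for $B\ge1000$ (Theorem 5.2). For large buffers this removes more than three fifths of the gap between $1.419$ and $\sqrt3$, although it does not close it.
- On instances with non-decreasing values it is $(R^*+2/B)$-competitive, while every deterministic algorithm has ratio $R^*+\Omega(1/B)$ (Theorems 6.1 and 6.2).
- The bounds in the first item also hold for packets with deadlines, provided that every packet can be scheduled in exactly $B$ slots (Corollary 5.3).

The algorithm, given in Section 4, fixes a target ratio $R$. It drops its cheapest packet whenever it would still achieve ratio $R$ if no more packets arrived. It is thus $R$-competitive by construction, and what needs proof is that its queue never overflows. We show this in Section 5 with a potential function. The potential depends on a *price* that is chosen in hindsight and only increases with time.

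**Past work.** The model goes back to Mansour, Patt-Shamir, and Lapid [12] and to Kesselman et al. [9], who proved that the greedy algorithm is $2$-competitive. Kesselman, Mansour, and van Stee [10] introduced the *preemptive greedy* algorithm and obtained ratio $1.983$. Bansal et al. [3] achieved $1.75$ with a variant of it. Englert and Westermann [6] then showed that preemptive greedy is $\sqrt3$-competitive, and that no choice of its parameter gives a ratio below $1.707$. The bound $\sqrt3$ has remained the best known; see [7, 8].

Andelman, Mansour, and Zhu [1] proved a lower bound of $\sqrt2$, which was raised to $1.419$ in [10]. The case $B=2$ has been treated separately, with ratio about $1.434$ (see [1, 7]). For two packet values, optimal algorithms are known [6].

In the model with deadlines, instances in which all packets have the same number of available slots are called *uniform*. With two slots the optimal ratio is about $1.377$ [4]. For a general number of slots, the best deterministic bound we are aware of is $\phi$, due to Li, Sethuraman, and Stein [11].

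## 2 Preliminaries

**The online FIFO problem.** Time is divided into steps. In each step, finitely many packets with positive values arrive one after another. An arriving packet is appended to the queue, and the algorithm may then drop any packets, including the new one. Afterwards at most $B$ packets may remain. At the end of the step, the head of the queue is transmitted, if there is one.

The *profit* of a schedule is the total value it transmits. An online algorithm is $R$-*competitive* if, on every instance, $R$ times its profit is at least the optimal offline profit $\mathsf{OPT}$.

**Conventions.** Instances are finite, and the computation continues after the last arrival until all buffers are empty. We often identify a packet with its value. We write $w(X)$ for the sum of a multiset $X$, and $x^+=\max(x,0)$. Throughout, $R>1$ is the target ratio and $\rho=R-1$.

## 3 The Reference Buffer and its Properties

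We bound $\mathsf{OPT}$ by the profit of a greedy schedule that ignores the FIFO constraint. This is a standard relaxation; see, for example, [2].

The *reference buffer* is a multiset $V$ of exactly $B$ non-negative numbers, initially all zero.

- When a packet of value $w$ arrives, we insert $w$ into $V$ and delete a smallest element, possibly $w$ itself.
- At the end of each step, we delete a largest element $m$, add $m$ to the reference profit $\mathsf{REF}$, and insert a zero.

**Lemma 3.1.** *Consider any schedule that stores at most $B$ packets and transmits at most one packet per step, in any order. Its profit is at most the final value of $\mathsf{REF}$.*

*Proof.* Fix $u\ge0$ and count only packets of value greater than $u$. Let $x$ be the number the schedule has transmitted and $y$ the number it stores. Define $x^*$ and $y^*$ in the same way for the reference buffer. We show by induction that
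$$x^*\ge x\qquad\text{and}\qquad x^*+y^*\ge x+y .$$

Drops by the schedule and arrivals of uncounted packets preserve both inequalities. When a counted packet arrives, $x+y$ grows by at most $1$. The sum $x^*+y^*$ grows by $1$ unless $y^*=B$, and in that case $x^*+y^*\ge x+B\ge x+y$.

A transmission changes neither sum and increases $x$ by at most $1$. It increases $x^*$ by $1$ unless $y^*=0$, and in that case $x^*\ge x+y\ge x$.

Integrating the final inequality $x^*\ge x$ over $u$ proves the lemma. ∎

## 4 Online Algorithm

**Intuitions.** An online algorithm faces two threats. If the input stops, it regrets the packets it dropped. If a burst of valuable packets arrives, it regrets the time it spent on cheap ones. The first threat can be measured exactly, because the reference buffer bounds the optimum of the input seen so far. Our algorithm keeps just enough value to survive this threat. It spends everything else on shortening its queue, which protects it against the second.

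**Notation.** We denote the algorithm's queue by $Q$ and its profit so far by $\mathsf{ALG}$. The algorithm also maintains $V$ and an *account* $\sigma$, initially $0$.

> **Algorithm $\mathsf{Spend}(R)$**
>
> *When a packet of value $w$ arrives:*
> 1. append it to $Q$
> 2. insert $w$ into $V$ and delete a smallest element $v$ of $V$
> 3. $\sigma\leftarrow\sigma+\rho w+v$
> 4. **while** $Q\neq\emptyset$ and $\sigma\ge R\cdot\min Q$: drop a cheapest packet $f\in Q$ and set $\sigma\leftarrow\sigma-Rf$
>
> *At the end of each step:*
>
> 5. transmit the head of $Q$, if there is one
> 6. replace a largest element of $V$ by $0$

The algorithm never checks the length of $Q$. In the analysis we let it run with an unbounded queue, and we prove that $|Q|\le B$ whenever the loop in line 4 ends.

We divide the computation into *events*: arrivals (lines 1–3), drops (single iterations of line 4), and transmissions (lines 5–6).

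**Observation 4.1.** *The following hold.*

(a) *At all times, $\sigma=R\,(\mathsf{ALG}+w(Q))-(\mathsf{REF}+w(V))$ and $\sigma\ge0$.*

(b) *Right after the algorithm transmits a packet of value $f$, we have $\sigma<Rf$, and $V$ contains a zero.*

*Proof.* Both sides of the equation in (a) increase by $Rw-(w-v)$ at an arrival, decrease by $Rf$ at a drop, and are unchanged by a transmission. The loop condition keeps $\sigma\ge0$.

When the loop ends with $Q\ne\emptyset$, we have $\sigma<R\cdot\min Q$. Transmissions do not change $\sigma$ and do not decrease $\min Q$. Together with line 6, this gives (b). ∎

**The burst surplus.** The second threat is measured by the function
$$H(W)=\sigma+\rho BW+\sum_{v\in V}\min(v,W)-R\sum_{f\in Q}\min(f,W),\qquad W\ge0 .$$
If $|Q|\le B$, this is the value that the expression in Observation 4.1(a) would take if $B$ packets of value $W$ arrived and both buffers kept their $B$ best packets.

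**Lemma 4.2.** *Suppose that $H(\min Q)\ge0$ whenever the loop ends with $Q\neq\emptyset$. Then $\mathsf{Spend}(R)$ respects the capacity $B$ and is $R$-competitive.*

*Proof.* Suppose that the loop ends with $|Q|\ge B+1$, and let $W=\min Q$. Then
$$H(W)\le\sigma+\rho BW+BW-R(B+1)W=\sigma-RW<0,$$
a contradiction. At the end of the computation $w(Q)=w(V)=0$. Observation 4.1(a) and Lemma 3.1 then give $R\cdot\mathsf{ALG}\ge\mathsf{REF}\ge\mathsf{OPT}$. ∎

We will use the following property of drops twice.

**Observation 4.3.** *If $H(f)\ge0$ right after a packet of value $f$ is dropped, then at that moment $H(W)\ge0$ for all $W\le f$.*

*Proof.* All remaining packets have value at least $f$, so $H$ is concave on $[0,f]$. Moreover, $H(0)=\sigma\ge0$. ∎

**An example.** If $B$ packets of value $1$ arrive in the first step, the algorithm at once drops $\lfloor\rho B/R\rfloor$ of them. If the input stops, its ratio is essentially $R$. If instead one packet of value $\alpha>1$ arrives in each later step, each such arrival pays for $\rho\alpha/R$ further drops. The larger $\alpha$ is, the sooner the valuable packets reach the head.

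**Comparison to previous algorithms.** The closest predecessor of $\mathsf{Spend}$ is the *account strategy* of Englert and Westermann [6] for two packet values, which also collects credit and spends it on dropping cheap packets. Guarding against an immediate end of the input is also the principle of threat-based policies in online trading [5].

The earlier algorithms for general values [3, 6, 10] let an arriving packet preempt at most one packet, chosen by position among those that are cheaper by a fixed factor. $\mathsf{Spend}$ has no such threshold, it may drop many packets at once, and it always drops the cheapest. The last property is what allows the price in our analysis to be monotone.

## 5 Competitive Analysis

By Lemma 4.2, it suffices to show that $H(W)\ge0$ for all $W$ at all times. The algorithm is invariant under scaling of the values, so we set up the potential for $W=1$.

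### 5.1 Exchange Rates

A unit of credit is worth more when the packets near the head are cheap, since it then pays for more drops. We express this by an exchange rate.

Let $a:(0,\infty)\to[1,\infty)$ be continuous and non-increasing, with $a(x)=1$ for $x\ge1$. For $x>0$ and $0<s\le1$, put
$$b(x)=\min(x,1)\,a(x),\qquad I(s)=b(s)+\int_s^1a(u)\,du-1 .$$
Note that $I(s)\ge0$ and $I(1)=0$. We call $a$ *admissible* for $(R,B)$ if it satisfies three conditions:

- **(E1)** $b$ is non-decreasing.
- **(E2)** $(Rs+\rho w)\,a(s)\ge R\,b(w)$ for all $0<s\le w\le1$.
- **(E3)** $\rho\,b(s)+(1+\rho/B)\,I(s)\le\rho$ for all $0<s\le1$.

Condition (E2) extends to $w>1$, because then $b(w)=b(1)$. The next lemma is a calculation, which we give in Appendix A.

**Lemma 5.1.** *An admissible function exists with some $R<1.6$ if $B\ge2$, with some $R<1.548$ if $B\ge10$, and with some $R<1.534$ if $B\ge1000$.*

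### 5.2 The Potential Function

Fix an admissible function $a$. For a *price* $s\in(0,1]$, define
$$C_s(v)=\int_0^{\min(v,1)}a(\max(u,s))\,du,\qquad c_s(v)=\min\{C_s(v),\,R\,b(s)\},$$
$$\ell_s(f)=R\,\min(f,1)\,a(\max(f,s))=\begin{cases}R\,f\,a(s)&\text{if } f\le s,\\ R\,b(f)&\text{if } f\ge s.\end{cases}$$
From the definitions we have $C_s(1)=1+I(s)$ and
$$a(s)\min(v,s)\ \le\ c_s(v)\ \le\ a(s)\,v. \tag{5.1}$$

The potential at price $s$ is
$$\Psi_s=a(s)\,\sigma+\rho B-(B+\rho)\,I(s)+\sum_{v\in V}c_s(v)-\sum_{f\in Q}\ell_s(f).$$
At price $1$ it equals the burst surplus, that is, $\Psi_1=H(1)$.

We also define the *excess* of a packet over the price. It is $e_s(f)=R\,b(f)-R\,b(s)$ for $f>s$, and $e_s(f)=0$ otherwise. By (E1), $e_s(f)\ge0$. For every $f$,
$$\ell_s(f)=R\,a(s)\min(f,s)+e_s(f). \tag{5.2}$$

### 5.3 Overview of the Analysis

The proof rests on five properties of the potential, valid for every price $s\in(0,1]$.

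- **(P1)** An arrival does not decrease $\Psi_s$.
- **(P2)** Dropping a packet of value at most $s$ does not change $\Psi_s$.
- **(P3)** Transmitting a packet of value $f\ge s$ increases $\Psi_s$ by at least $e_s(f)$.
- **(P4)** Right after a packet of value $s$ is transmitted, $\Psi_{s'}\ge\Psi_s$ for all $s'\in[s,1]$.
- **(P5)** At any moment when $H(s)\ge0$, we have $\Psi_s+\sum_{f\in Q}e_s(f)\ge0$.

We prove them in Sections 5.4–5.6. First we derive the main result from them.

**Theorem 5.2.** *If an admissible function exists for $(R,B)$, then $\mathsf{Spend}(R)$ respects the capacity $B$ and is $R$-competitive. In particular, it achieves ratio $1.6$ for $B\ge2$, ratio $1.548$ for $B\ge10$, and ratio $1.534$ for $B\ge1000$.*

*Proof.* We show by induction over events that $H(W)\ge0$ for all $W$. The theorem then follows from Lemmas 4.2 and 5.1.

The claim holds whenever $Q$ is empty, which covers the initial state and idle steps. An arrival changes $H(W)$ by
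$$\rho\,(w-\min(w,W))+(v-\min(v,W))\ge0 .$$
Dropping a packet $f$ does not change $H(W)$ for $W\ge f$, and Observation 4.3 handles $W<f$. Transmitting a packet of value at least $W$ changes $H(W)$ by at least $RW-W\ge0$.

It remains to consider the transmission of a packet $p_0$ of value $s_0<W$. By scaling, assume that $W=1$.

*The chain.* We define packets $p_0,p_1,\dots,p_k$ with values $s_0>s_1>\dots>s_k$, going back in time. Given $p_i$, look at the packets transmitted while $p_i$ waits in the queue. If none of them is cheaper than $p_i$, stop and set $k=i$. Otherwise, let $p_{i+1}$ be the last of them that is cheaper than $p_i$.

*The phases.* Phase $k$ starts right after the arrival event of $p_k$. For $i<k$, phase $i$ starts right after the transmission of $p_{i+1}$. Each phase $i$ ends with the transmission of $p_i$, so the phases $k,k-1,\dots,0$ are consecutive.

Packet $p_i$ is in the queue throughout phase $i$. Hence every packet dropped in this phase has value at most $s_i$. By the choice of the chain, every packet transmitted in this phase has value at least $s_i$. Properties (P1)–(P3) therefore show that $\Psi_{s_i}$ does not decrease during phase $i$.

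*The first phase.* At the start of phase $k$ we have $H(s_k)\ge0$ by the induction hypothesis. By (P5), at that moment
$$\Psi_{s_k}\ge-\sum_{f\in Q}e_{s_k}(f).$$
A packet with a non-zero term in this sum is more valuable than $p_k$, so it cannot be dropped while $p_k$ is in the queue. It also precedes $p_k$, so by the FIFO rule it is transmitted in phase $k$. By (P3), these transmissions repay the entire sum. Thus $\Psi_{s_k}\ge0$ at the end of phase $k$.

*The later phases.* Put $s_{-1}=1$. If $\Psi_{s_i}\ge0$ at the end of phase $i$, then (P4) gives $\Psi_{s_{i-1}}\ge0$ at the same moment. For $i>0$ this inequality persists to the end of phase $i-1$. Applying this for $i=k,\dots,0$, we obtain $H(1)=\Psi_1\ge0$ right after the transmission of $p_0$. ∎

**Corollary 5.3.** *The same ratios are achievable for scheduling packets with deadlines when every packet released at time $r$ has deadline $r+B-1$.*

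*Proof.* Since $|Q|\le B$, every packet transmitted by $\mathsf{Spend}$ meets its deadline. At any time $t$, the released packets that an optimal schedule has yet to transmit all have deadlines in $[t,t+B-1]$. There are thus at most $B$ of them, and Lemma 3.1 applies to this schedule. ∎

### 5.4 Packet Arrivals and Drops

We first prove (P1). Suppose that $w$ arrives and $v$ is deleted from $V$. By (5.1), the potential changes by
$$a(s)(\rho w+v)+c_s(w)-c_s(v)-\ell_s(w)\ \ge\ \rho w\,a(s)+c_s(w)-\ell_s(w).$$
We show that the right-hand side is non-negative.

*Case 1:* $c_s(w)=C_s(w)$. Let $x=\min(w,1)\,a(\max(w,s))$, so that $\ell_s(w)=Rx$. Since $a$ is non-increasing, $w\,a(s)\ge x$ and $C_s(w)\ge x$. The right-hand side is therefore at least $\rho x+x-Rx=0$.

*Case 2:* $c_s(w)=R\,b(s)$. If $w\le s$, then $\ell_s(w)\le R\,b(s)$. If $w>s$, the required inequality is (E2).

For (P2), dropping a packet $f\le s$ decreases $a(s)\sigma$ by $R f a(s)$ and removes the term $-\ell_s(f)=-Rf\,a(s)$. The two changes cancel.

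### 5.5 Transmitting a Packet

Suppose that a packet $f\ge s$ is transmitted, and that $m$ is replaced by $0$ in $V$. The potential changes by
$$\ell_s(f)-c_s(m)\ \ge\ R\,b(f)-R\,b(s)\ =\ e_s(f),$$
which proves (P3).

For (P4), let $s\le s'\le1$ and put
$$D=I(s)-I(s')=\int_0^1\big[a(\max(u,s))-a(\max(u,s'))\big]\,du .$$
The integrand is non-negative, and on $[0,s]$ it equals $a(s)-a(s')$. Hence
$$D\ge s\,(a(s)-a(s'))\qquad\text{and}\qquad D\ge C_s(v)-C_{s'}(v)\ \text{ for every } v .$$
By Observation 4.1(b), $\sigma<Rs$ and $V$ contains a zero. We compare $\Psi_{s'}$ with $\Psi_s$ term by term.

- The term $a(s)\sigma$ decreases by at most $Rs\,(a(s)-a(s'))\le RD$.
- The term $-(B+\rho)I(s)$ increases by $(B+\rho)D$.
- Since $b(s')\ge b(s)$, each $c_s(v)$ decreases by at most $D$, and it is unchanged for $v=0$. The sum over $V$ thus decreases by at most $(B-1)D$.
- No $\ell_s(f)$ increases.

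The total change is at least $\big(B+\rho-R-(B-1)\big)D=0$, which proves (P4).

### 5.6 Starting the First Phase

By (5.1) and (5.2),
$$\begin{aligned}\Psi_s+\sum_{f\in Q}e_s(f)&\ \ge\ a(s)\Big[\sigma+\sum_{v\in V}\min(v,s)-R\sum_{f\in Q}\min(f,s)\Big]+\rho B-(B+\rho)I(s)\\&\ =\ a(s)H(s)+B\big[\rho-\rho\,b(s)-(1+\rho/B)\,I(s)\big].\end{aligned}$$
If $H(s)\ge0$, this is non-negative by (E3). This proves (P5) and completes the analysis.

## 6 Instances with Non-Decreasing Values

Call an instance *non-decreasing* if every packet is at least as valuable as all earlier ones. Let $\eta=R^*-1\approx0.4196$, so that $4\eta^2(1+\eta)=1$. This equation says that the following quadratic form has discriminant zero, and therefore
$$\eta^2W^2-Ws+(1+\eta)s^2\ \ge\ 0\qquad\text{for all }W,s. \tag{6.1}$$

**Theorem 6.1.** *For $R=R^*+2/B$, Algorithm $\mathsf{Spend}(R)$ respects the capacity $B$ and is $R$-competitive on non-decreasing instances.*

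*Proof.* Here we let the price $s$ be the value of the next packet that the algorithm transmits, or $\infty$ if there is none. The price changes only right after a transmission, and it never decreases. Whenever $Q\ne\emptyset$ we have $\min Q\le s$.

For $W>0$, define
$$\theta=\frac{\big((1-\eta)W-s\big)^+}{\rho W},\qquad E=\frac{R\,\big((1-\eta)^2W^2-s^2\big)^+}{2\rho W},$$
$$\Phi(W)=(1+\theta)\sigma+\rho BW-E+\sum_{v\in V}\min(v,\,W,\,\eta W+s)-\sum_{f\in Q}\big[R\min(f,W)+\eta(W-f)^+\big].$$

We record three facts. First, $\theta$ is non-decreasing in $W$. Second, $E$ vanishes for small $W$, and since $R/\rho\le(1+\eta)/\eta$, its slope in $W$ is at most
$$R(1-\eta)^2/\rho<1.2 .$$
Third, $\Phi(W)=H(W)$ whenever $W\le s$ and no packet in $Q$ is cheaper than $W$.

By the third fact and Lemma 4.2, it suffices to show by induction over events that $\Phi(W)\ge0$ for all $W$. When $Q$ is empty, this holds because $\rho B\ge2$ and $E\le1.2\,W$.

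*Arrival of $w$.* For $W\le w$, the change of $\Phi(W)$ is at least
$$(1+\theta)\rho W+\min(W,\eta W+s)-RW=0 .$$
Now let $W\ge w$. All packets in $Q$ have value at most $w$. There are at most $B+1$ of them, by the induction hypothesis and the proof of Lemma 4.2. So on $[w,\infty)$ the slope of $\Phi$ is at least
$$\rho B-\eta(B+1)-1.2=0.8-\eta>0,$$
and $\Phi(W)\ge\Phi(w)\ge0$.

*Drop of $f$.* Here $f\le s$. For $W\ge f$, the change is $\eta(W-f)-\theta Rf$. This is non-negative if $\theta=0$. Otherwise $s<(1-\eta)W$, and
$$\theta Rf\ \le\ \frac{(1+\eta)\,s\,((1-\eta)W-s)}{\eta W}\ \le\ \eta(W-s)\ \le\ \eta(W-f),$$
where the middle inequality is a rearrangement of (6.1). On $(0,f]$ we have $\Phi=H$, so Observation 4.3 applies.

*Transmission.* The transmitted packet has value $s$. At the old price, the change is at least
$$R\min(s,W)+\eta(W-s)^+-\min(W,\eta W+s),$$
which is non-negative because $R\ge1+\eta$.

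We then raise the price continuously to its new value. At an intermediate price $u<(1-\eta)W$, the term $\theta\sigma$ decreases at rate $\sigma/(\rho W)$, while $-E$ increases at rate $Ru/(\rho W)$. By Observation 4.1(b), $\sigma<Rs\le Ru$. At higher prices both terms are constant, and no other term decreases. ∎

The next theorem shows that both the constant and the order of the error term are optimal. The bound $1.419$ is due to Kesselman, Mansour, and van Stee [10]. In Appendix B we give a proof, along the lines of [1, 10], that also yields the $1/B$ term.

**Theorem 6.2.** *For all sufficiently large $B$, no deterministic online algorithm has competitive ratio below $R^*+1/(20B)$, even on non-decreasing instances.*

## 7 Final Comments

For large buffers, the optimal deterministic ratio in the FIFO model is now known to lie between $1.419$ and $1.534$. Its exact value remains open. By Theorem 6.1, a better asymptotic lower bound would have to use instances in which values sometimes decrease.

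The two analyses indicate where the remaining difficulty lies. On general instances, cheap packets that arrive late can use up the account, although dropping them does nothing for the valuable packets ahead of them. An algorithm that closes the gap may have to take positions into account when it chooses what to drop.

It would also be interesting to know how much randomization helps in the FIFO model. For uniform deadlines, Corollary 5.3 makes no use of the freedom to reorder packets, so a smaller ratio may well be possible.

## A Appendix: An Admissible Exchange Rate

We prove Lemma 5.1. For a parameter $\kappa\in(0,1)$, let
$$t=\frac{\kappa}{1-\kappa},\qquad x_0=\kappa^{1+t},\qquad K=(1-\kappa)\,\kappa^t,\qquad R=\frac1{1-K}.$$
Then $K=\rho/R$ and $x_0+K=\kappa^t=x_0^{\kappa}<1$. The concave function $x^\kappa$ has slope $1$ at $x_0$, so
$$x^\kappa\le x+K\qquad\text{for all }x>0. \tag{A.1}$$

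Define
$$a(x)=\begin{cases}x^{-\kappa}&\text{for }0<x\le x_0,\\ 1/(x+K)&\text{for }x_0\le x\le1-K,\\ 1&\text{for }x\ge1-K.\end{cases}$$
This function is continuous and non-increasing, and (E1) holds on each piece. Integration gives
$$I_0:=\lim_{s\to0}I(s)=t-t\ln\kappa+K-1 .$$

For $B\ge B_0$ we use the following parameters, where $\lambda=1+\rho/B_0$. The computed values are rounded.

| $B_0$ | $\kappa$ | $x_0$ | $K$ | $\rho$ | $I_0$ | $\lambda I_0$ | $\kappa(\rho+\lambda)$ |
|---|---|---|---|---|---|---|---|
| 2 | 0.344 | 0.1966 | 0.37487 | 0.59966 | 0.4588 | 0.5964 | 0.653 |
| 10 | 0.367 | 0.2052 | 0.35400 | 0.54799 | 0.5149 | 0.5432 | 0.588 |
| 1000 | 0.374 | 0.2078 | 0.34785 | 0.53338 | 0.5329 | 0.5332 | 0.574 |

In each row,
$$x_0\ge(1-K)^2/4,\qquad \lambda I_0\le\rho,\qquad \kappa(\rho+\lambda)\ge\rho. \tag{A.2}$$

**Condition (E2).** After division by $R$, the condition reads $(s+Kw)\,a(s)\ge w\,a(w)$ for $0<s\le w\le1$.

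*Case 1:* $w\ge1-K$. By (A.1), $a(s)\ge1/(s+K)$ for every $s$. Hence
$$(s+Kw)\,a(s)\ge\frac{s+Kw}{s+K}\ge w=w\,a(w).$$

*Case 2:* $w<1-K$ and $s\le x_0$. By (A.1), $a(w)\le w^{-\kappa}$. It thus suffices that $(s+Kw)s^{-\kappa}\ge w^{1-\kappa}$, and this is (A.1) for $x=s/w$.

*Case 3:* $x_0<s\le w<1-K$. We need $(s+Kw)(w+K)\ge w(s+K)$, which simplifies to $s\ge w(1-K-w)$. The right-hand side is at most $(1-K)^2/4\le x_0$.

**Condition (E3).** Since $1+\rho/B\le\lambda$, it suffices to show that $g(s)=\rho\,b(s)+\lambda I(s)$ is at most $\rho$ on $(0,1]$. We have $I'(s)=s\,a'(s)$, so
$$g'(s)=a(s)\,\big[\rho-(\rho+\lambda)\,\varepsilon(s)\big],\qquad\text{where }\varepsilon(s)=-s\,a'(s)/a(s).$$
On the first piece $\varepsilon(s)=\kappa$, and on the second $\varepsilon(s)=s/(s+K)\ge\kappa$. By (A.2), $g$ is non-increasing on $(0,1-K]$, and therefore $g(s)\le\lambda I_0\le\rho$ there. On $[1-K,1]$ we have $g(s)=\rho s\le\rho$. ∎

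## B Appendix: The Lower Bound

We prove Theorem 6.2. Let $R=R^*+1/(20B)$. Suppose, for a contradiction, that on every non-empty non-decreasing instance, $R$ times the profit of some deterministic algorithm is strictly greater than $\mathsf{OPT}$.

The adversary plays in rounds. A round with base value $x$ begins with the release of $B$ packets of value $x$. Let $G$ and $O$ be the profits of the algorithm and of the adversary before the round; the adversary's buffer is empty at that point. Put
$$z=\frac{RG-O}{x}+\rho B .$$
In the first round $z=\rho B$. In every round $z>0$, because if the input stopped after these $B$ packets, the algorithm would gain at most $G+Bx$ and the adversary $O+Bx$. We show that $z$ decreases by a fixed positive amount in each round, which is impossible.

Let $\alpha^*=2R^*=1/(2\eta^2)$, and assume inductively that $z\le\rho B$. Choose $k$ and $\alpha$ by
$$k=\Big\lfloor\frac{RB+\rho-z}{R+\rho\alpha^*}\Big\rfloor,\qquad k\,(R+\rho\alpha)=RB+\rho-z .$$
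Then $k=\Theta(B)$ and $\alpha=\alpha^*+O(1/B)$, uniformly in $z$. The round lasts $k$ steps. In each of them one packet of value $\alpha x$ is released, the first right after the $B$ base packets.

Suppose that the algorithm first transmits a packet of value $\alpha x$ in step $j\le k$ of the round. By the FIFO rule it has no cheaper packets left, and the adversary stops the input. The algorithm gains at most $G+(j-1+j\alpha)x$ in total. The adversary keeps $B-1$ base packets and all later ones, gaining $O+(B-1+j\alpha)x$. Then $R$ times the algorithm's profit exceeds the adversary's profit by at most
$$x\,\big[z-RB-\rho+j(R+\rho\alpha)\big]\le0,$$
contrary to our assumption.

Hence the algorithm gains at most $kx$ in the round. The adversary drops the base packets, transmits each of the others on arrival, and gains $k\alpha x$. The next round has base value $\alpha x$, and its parameter $z'$ satisfies
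$$\alpha z'\le z+\rho B(\alpha-1)-k(\alpha-R).$$
Multiplying by $R+\rho\alpha$ and substituting for $k$ gives
$$\alpha(R+\rho\alpha)\,z'\ \le\ R\alpha z+B\,(\rho^2\alpha^2-\alpha+R)-\rho(\alpha-R).$$

Since $\eta^2\alpha^2-\alpha+R^*=\eta^2(\alpha-\alpha^*)^2=O(1/B^2)$, the last two terms add up to
$$\frac{2\eta(\alpha^*)^2+1}{20}-\eta R^*+O(1/B)\ <\ 0.39-0.59+O(1/B).$$
For large $B$ this is below $-1/10$. As $R\alpha\le\alpha(R+\rho\alpha)\le10$, we obtain $z'\le z-1/100$. ∎
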